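\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Riemann--Hilbert Problem}
\renewcommand{\d}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\av}{\alpha^\vee}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[A stochastic operator for Cauchy matrix models]{A stochastic operator for the hard edge of Cauchy matrix models of every Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every simple Lie algebra defines a multi-level log-gas on the half-line. In type $A_p$ at $\beta=2$ it is the eigenvalue process of the Cauchy chain of $p$ positive-definite matrices. In the first part of the paper we attach independent gamma weights to the eigenvalues. The resulting measure is stationary for an explicit diffusion, which a triangular Riemann--Hilbert problem turns into a linear equation. In the second part we determine the hard edge limit for every Lie type, every $\beta>0$ and general potentials. On the scale $n^{-h}$, where $h$ is the Coxeter number, all levels converge jointly to the spectra of one random differential operator, driven by a Brownian motion in the Cartan subalgebra. Level $j$ is read off in the $j$-th fundamental representation, and the potentials enter through a single constant. In rank one the operator is the stochastic Bessel operator. In types $A_2$ and $A_3$ at $\beta=2$ its spectra are the Meijer-G random point fields.
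\end{abstract}

\maketitle

\section{Introduction}
The smallest eigenvalues of a large positive-definite random matrix have two classical descriptions. For the Laguerre unitary ensemble they form a determinantal field with the Bessel kernel. For the Laguerre ensemble at any $\beta>0$, Ram\'irez and Rider \cite{RR} proved the prediction of Edelman and Sutton \cite{ES} that they converge to the spectrum of the stochastic Bessel operator
\begin{equation}\label{SBO}
-e^{(a+1)\tau+\frac{2}{\sqrt\beta}b_\tau}\,\frac{\d}{\d\tau}\,e^{-a\tau-\frac2{\sqrt\beta}b_\tau}\,\frac{\d}{\d\tau},\qquad \tau>0,
\end{equation}
where $b$ is a Brownian motion. The second description needs no determinantal structure. Rider and Waters \cite{RW} showed that it persists for $\beta\geq1$ and polynomial potentials $V$ with $V(x^2)$ uniformly convex. Both proofs rest on sparse matrix models of the kind introduced in \cite{DE}.

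For coupled matrices it is the first description that has been developed. The Cauchy chain is the law
\begin{equation}\label{chain}
\frac1{\mathcal Z}\,\frac{\prod_{j=1}^p(\det M_j)^{a_j}e^{-n\operatorname{tr}V_j(M_j)}}{\prod_{j=1}^{p-1}\det(M_j+M_{j+1})^n}\,\d M_1\cdots\d M_p
\end{equation}
on positive-definite Hermitian $n\times n$ matrices \cite{BGS1,BB}. For linear potentials its hard edge limit is the multi-level Meijer-G field. This was proved by Bertola, Gekhtman and Szmigielski for $p=2$ \cite{BGS3}, and by Bertola and Bothner for $p=3$ \cite{BB}. The latter authors conjectured that the limit is universal for all $p$, and asked more generally which local statistics coupled matrices can exhibit. One level of the field also governs products of Ginibre matrices \cite{KZ}.

The eigenvalues in \eqref{chain} interact through the Cartan matrix of type $A_p$. Other Cartan matrices give the quiver matrix models of \cite{KMMMP,Kos}, whose densities are powers of the master functions of \cite{SV}. Outside type $A$, or away from $\beta=2$, the biorthogonal polynomials of \cite{BB} are not available. We know of no published description of the joint hard edge limit in these cases.

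This paper gives one description that covers all of them. Specifically, we
\begin{enumerate}
\item find a diffusion that preserves the law of the eigenvalues, enlarged by gamma weights (Theorem \ref{thmdiff});
\item linearize this diffusion in each fundamental representation (Theorem \ref{thmlin});
\item construct a random operator for each simple Lie algebra and each $\beta>0$ (Definition \ref{defoper});
\item prove that its spectra are the joint hard edge limit for general potentials (Theorem \ref{main}).
\end{enumerate}
Steps (1) and (2) take the place of a sparse matrix model. The potentials need not be analytic or convex, and the equilibrium measures may have any number of cuts and arbitrary singular points away from the origin.

\section{Statement of results}
Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be a complex simple Lie algebra of rank $p$, with simple roots $\alpha_j$, coroots $\av_j$ and Chevalley generators $e_j,f_j$. Put $e=\sum_{j=1}^pe_j$. The highest root $\theta$ has height $h-1$, where $h$ is the Coxeter number. The $j$-th fundamental module has highest weight $\omega_j$ and highest vector $\vv_j$. The word ``real'' refers to the real form generated by the $e_j,f_j$.

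Give $\mathfrak h_\R$ the invariant inner product in which short coroots have squared length $2$, and set
\[
\kappa_{j\ell}=(\av_j,\av_\ell),\qquad d_j=\tfrac12\kappa_{jj},\qquad\text{so that}\quad\alpha_j(H)=(\av_j,H)/d_j .
\]
The Dynkin diagram is a tree. We fix signs $\eps_j=\pm1$, with $\eps_1=1$, that are opposite on adjacent nodes.

Level $j$ carries $n_j$ particles $0<x_{j,1}<\dots<x_{j,n_j}$, where $n_j/n\to\nu_j>0$. We label particles by $u=(j,r)$, and any quantity indexed by a level inherits the label: $d_u=d_j$, $V_u=V_j$, and so on. Put $\lambda_u=\eps_ux_u$. The \emph{Cauchy model of type $\mathfrak g$} is the probability measure
\begin{equation}\label{gas}
\frac1{\mathcal Z_n}\prod_{u<u'}|\lambda_u-\lambda_{u'}|^{\frac\beta2\kappa_{uu'}}\prod_ux_u^{\frac\beta2d_u(1+a_u)}e^{-\frac\beta2d_unV_u(x_u)}\,\frac{\d x_u}{x_u},\qquad\beta>0 .
\end{equation}
Here $a_j=\alpha_j(a)$ for a fixed $a\in\mathfrak h_\R$. We assume throughout that
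\begin{gather}
1+\alpha(a)\geq\delta\quad\text{for all positive roots $\alpha$ and some }\delta\in(0,1],\label{adm}\\
V_j\in C^2([0,\infty)),\qquad V_j(x)/\ln x\to\infty,\quad V_j'(x)=o(V_j(x))\quad\text{as }x\to\infty.\label{pot}
\end{gather}
For $\mathfrak g=\mathfrak{sl}_{p+1}$, $\beta=2$ and $n_j=n$, \eqref{gas} is the eigenvalue law of \eqref{chain}. Condition \eqref{adm} is then the integrability condition $a_k+\dots+a_\ell>-1$ of \cite{BB}.

Let $B$ be a two-sided standard Brownian motion in $\mathfrak h_\R$ with $B_0=0$, and put
\[
X_t=\sqrt{2/\beta}\,B_t+at .
\]

\subsection{Part I: exact dynamics for finite $n$}
Attach to each particle an independent gamma variable $y_u$ of shape $\frac\beta2d_u$ and mean $1$. Call the joint law of positions and weights $\mathbb P_n$.

\begin{theorem}\label{thmdiff}
The system
\begin{equation}\label{SDE}
\begin{aligned}
\d\ln x_u&=(1-y_u)\,\d t,\\
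\d\ln y_u&=\Big(nx_uV_u'(x_u)-y_u-\sum_{u'\neq u}\frac{\kappa_{uu'}}{d_u}\,\frac{y_{u'}\lambda_u}{\lambda_u-\lambda_{u'}}\Big)\d t-\d\alpha_u(X_t)
\end{aligned}
\end{equation}
has no explosions and no collisions within a level, and it leaves $\mathbb P_n$ invariant.
\end{theorem}

Terms with $\kappa_{uu'}=0$ are omitted. The noise has only $p$ components, however many particles there are. To linearize \eqref{SDE}, write $u\in j$ if $u$ belongs to level $j$, and introduce
\[
\Pi_j(z)=\prod_{u\in j}\Big(1-\frac z{\lambda_u}\Big),\qquad m_j(z)=\sum_{u\in j}\frac{y_uz}{z-\lambda_u},\qquad M_\pm=\sum_{\eps_j=\pm1}m_jf_j,\qquad\Theta=\sum_jm_j\av_j .
\]

\begin{problem}\label{RHP}
Find a rational function $\Gamma(z)$ with values in the unipotent group $\exp\mathfrak n_-$ such that
\begin{itemize}
\item $\Gamma_\pm=\Gamma e^{-M_\pm}$ has no poles in $\{\pm\Re z\geq0\}\cup\{\infty\}$;
\item $\Gamma(0)=1$.
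\end{itemize}
\end{problem}

This is a degree-zero analogue, for atomic weights and general $\mathfrak g$, of \cite[Problem 2.3]{BB}. Generators $f_j$ with the same sign $\eps_j$ commute. Hence
\[
F_j(z):=\Ad_{\Gamma(z)}f_j=\Ad_{\Gamma_{\eps_j}(z)}f_j
\]
has no poles in the half-plane $\eps_j\Re z\geq0$, which contains the particles of level $j$.

\begin{theorem}\label{thmlin}
Problem \ref{RHP} has a unique solution, smooth in the positions and weights. Along \eqref{SDE}, the vector $\psi_j(z)=\Pi_j(z)\Gamma(z)\vv_j$ satisfies the Stratonovich equation
\begin{equation}\label{lin}
\d\psi_j=\big(e-z\partial_z+A(z)\big)\psi_j\,\d t+\big(\circ\d X-\omega_j(\circ\d X)\big)\psi_j,
\end{equation}
where
\[
A(z)=n\sum_ux_uV_u'(x_u)\,\frac{y_uz}{z-\lambda_u}\,F_u(\lambda_u).
\]
\end{theorem}

\subsection{Part II: the eigenvalues near the origin}
The off-diagonal part of the Cartan matrix, with its sign reversed, has Perron--Frobenius eigenvalue $2\cos(\pi/h)$. Let $w$ be the corresponding eigenvector:
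\begin{equation}\label{PF}
\sum_{\ell\neq j}\frac{|\kappa_{j\ell}|}{d_j}\,w_\ell=2\cos(\pi/h)\,w_j,\qquad\min_jw_j=1 .
\end{equation}
Let $e_0$ be the real root vector of weight $-\theta$ for which, with principal branches,
\begin{equation}\label{norm}
e+ze_0\quad\text{is conjugate to}\quad\Theta_w(z):=\sum_jw_j(-\eps_jz)^{1/h}\av_j,\qquad\Im z>0 .
\end{equation}
This only fixes the sign and scale of $e_0$. That it is possible is shown in Section \ref{secconst}.

\begin{definition}[Stochastic oper]\label{defoper}
Let $g_\tau(\zeta)$ be the solution of
\begin{equation}\label{oper}
\frac{\d g_\tau}{\d\tau}=g_\tau\Big(\sum_{j=1}^pe^{\alpha_j(X_\tau)}e_j+\zeta\,e^{-\tau-\theta(X_\tau)}e_0\Big),\qquad g_0=1 .
\end{equation}
The $j$-th spectral determinant $Q_j(\zeta)$ is the coefficient of $\vv_j$ in $\lim_{\tau\to\infty}g_\tau(\zeta)\vv_j$.
\end{definition}

The limit exists by Lemma \ref{lemseries}. By Lemma \ref{lemLLN}, the empirical measures $n^{-1}\sum_{u\in j}\delta_{x_u}$ converge to deterministic equilibrium measures $\mu_j$. Our main result is the following.

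\begin{theorem}\label{main}
Let $\mathfrak g$ be any simple Lie algebra, let $\beta>0$, and assume \eqref{adm} and \eqref{pot}.
\begin{enumerate}
\item There is a constant $c\geq0$ such that, for every $j$,
\begin{equation}\label{density}
\lim_{x\downarrow0}x^{-1/h}\mu_j\big((0,x]\big)=\frac{\sin(\pi/h)}{\pi/h}\,w_j\,c^{1/h}.
\end{equation}
If $\inf V_j'>0$ for all $j$, in particular for linear potentials, then $c>0$.
\item As $n\to\infty$,
\[
\big(\Pi_j(\zeta/n^h)\big)_{j=1}^p\longrightarrow\big(Q_j(c\zeta)\big)_{j=1}^p
\]
in law, for the topology of locally uniform convergence on $\C$.
\item Almost surely $Q_j(\zeta)=\prod_{r=1}^\infty(1-\eps_j\zeta/\xi_{j,r})$ with $0<\xi_{j,1}\leq\xi_{j,2}\leq\dots<\infty$. If $c>0$, then
\[
\big(c\,n^hx_{j,r}\big)_{j,r}\longrightarrow(\xi_{j,r})_{j,r}
\]
in finite-dimensional distributions. If $c=0$, then $n^hx_{j,1}\to\infty$ in probability for all $j$.
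\end{enumerate}
\end{theorem}

The law of $(\xi_{j,r})$ depends only on $\mathfrak g$, $\beta$ and $a$. For the chain it consists of the spectra of one scalar operator of order $p+1$ under $p$ different boundary conditions; see Section \ref{secchain}.

\begin{remark}
We do not compute correlation kernels. For \eqref{chain}, the theorem gives existence and universality of the limiting point field for every $p$ when $c>0$. We identify this field with the Meijer-G formulas of \cite[Conjecture 2.10]{BB} only for $p\leq3$, in Section \ref{secBB}. We also do not study the larger scales that become relevant when $c=0$.
\end{remark}

\begin{remark}
Several ingredients come from other settings. The gamma weights are modelled on the spectral weights of \cite{DE}. The view of $(\lambda_u,y_u)$ as coordinates on rational maps into the flag variety comes from the geometry of monopole spaces; see \cite{BDF}. Without noise, \eqref{oper} is an affine oper of the kind used in the ODE/IM correspondence \cite{DDMST,MRV}. Since \eqref{gas} is built from coroots, it is the master function of the Langlands dual of $\mathfrak g$, as the Gaudin model suggests \cite{Fr}. At $\zeta=0$, \eqref{oper} gives the exponential functionals studied in \cite{BO}. Integration-by-parts identities are used to characterize random matrix statistics, in a different way, in \cite{BH}.
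\end{remark}

Section \ref{part1} proves Theorems \ref{thmdiff} and \ref{thmlin}, together with a priori bounds on $\Gamma$. Section \ref{part2} proves Theorem \ref{main} and closes with comparisons to earlier results.

\section{Part I. Finite $n$: proof of Theorems \ref{thmdiff} and \ref{thmlin}}\label{part1}
Write \eqref{gas} as $\mathcal Z_n^{-1}e^{-\beta\mathcal E/2}\prod\d\ln x_u$, and put
\begin{gather*}
\mathbf n=\sum_jn_j\av_j,\qquad\mathbf k(s)=\sum_{\ln x_u\leq s}\av_u,\qquad G(s)=\tfrac12|\mathbf k(s)|^2+(a,\mathbf k(s)),\\
L_{uu'}=-\kappa_{uu'}\ln\big|1-\eps_u\eps_{u'}e^{-|\ln x_u-\ln x_{u'}|}\big|\geq0 .
\end{gather*}

\begin{lemma}\label{lemcoer}
We have $G\geq\frac\delta2|\mathbf k|^2$ and
\begin{equation}\label{energy}
\mathcal E=\int_{-\infty}^0G\,\d s-\int_0^\infty\big(G(\infty)-G\big)\d s+\sum_{u<u'}L_{uu'}+n\sum_ud_uV_u(x_u).
\end{equation}
Consequently there are constants $c_1,C>0$, independent of $n$, with
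\begin{equation}\label{coer}
\mathcal E\geq c_1\int_{-\infty}^0|\mathbf k|^2\,\d s+\sum_{u<u'}L_{uu'}+c_1n\sum_uV_u^+(x_u)-Cn^2 .
\end{equation}
In particular $\mathcal Z_n<\infty$, and $\mathcal E$ has compact sublevel sets in the configuration space.
\end{lemma}

\begin{proof}
Write $\mathbf k$ as a sum of as few positive coroots $\gamma^\vee$ as possible. Their mutual inner products are nonnegative, since otherwise two of them would add up to a coroot. So $\sum|\gamma^\vee|^2\leq|\mathbf k|^2$, and by \eqref{adm},
\[
(a,\mathbf k)=\tfrac12\sum\gamma(a)|\gamma^\vee|^2\geq-\tfrac12(1-\delta)|\mathbf k|^2 .
\]
Next, $\kappa_{uu'}\ln|\lambda_u-\lambda_{u'}|=\kappa_{uu'}\max(\ln x_u,\ln x_{u'})-L_{uu'}$. Listing the particles in increasing order shows that
\[
\sum_{u<u'}\kappa_{uu'}\max(\ln x_u,\ln x_{u'})+\sum_ud_u(1+a_u)\ln x_u=\int s\,\d G(s).
\]
Integration by parts gives \eqref{energy}. The second integral in \eqref{energy} is $O(n\sum\ln^+x_u)$ and is absorbed by the potentials, which gives \eqref{coer}. Finally, the integral in \eqref{coer} dominates a positive multiple of $\sum\ln^-x_u$, and $L_{uu'}\to\infty$ at a collision within a level.
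\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdiff}]
In the coordinates $(\ln x_u,\ln y_u)$, the density of $\mathbb P_n$ is proportional to $e^{-\beta U/2}$, where $U=\mathcal E+\sum d_u(y_u-\ln y_u)$. Introduce the vector fields
\begin{gather*}
\mathsf R=-\sum_uy_u\,x_u\partial_{x_u}-\sum_u\Big(y_u+\sum_{u'\neq u}\frac{\kappa_{uu'}}{d_u}\frac{y_{u'}\lambda_u}{\lambda_u-\lambda_{u'}}\Big)y_u\partial_{y_u},\\
\mathsf S=\sum_ux_u\partial_{x_u},\qquad\mathsf P=\sum_u\varphi_u\,y_u\partial_{y_u},\qquad\mathsf D_H=\sum_u\alpha_u(H)\,y_u\partial_{y_u},
\end{gather*}
where $\varphi_u=nx_uV_u'(x_u)$. If $(H_k)$ is an orthonormal basis of $\mathfrak h_\R$, the generator of \eqref{SDE} is
\[
\mathcal L=\mathsf W+\frac1\beta\sum_k\mathsf D_{H_k}^2,\qquad\mathsf W=\mathsf R+\mathsf S+\mathsf P-\mathsf D_a .
\]
Put $Y=\sum y_u\av_u$. The identity $\frac{\lambda_u}{\lambda_u-\lambda_{u'}}+\frac{\lambda_{u'}}{\lambda_{u'}-\lambda_u}=1$ gives
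\begin{gather*}
\mathsf R\sum_ud_uy_u=-\tfrac12|Y|^2,\\
\mathsf R\Big(\sum_ud_u\ln y_u+\sum_{u<u'}\kappa_{uu'}\ln|\lambda_u-\lambda_{u'}|\Big)=\sum_ud_uy_u-(Y,\mathbf n).
\end{gather*}
Therefore
\begin{align*}
\mathsf RU&=-\tfrac12|Y|^2+(Y,\mathbf n+a)-\sum d_u\varphi_uy_u,&\mathsf PU&=\sum d_u\varphi_u(y_u-1),\\
\mathsf SU&=-\tfrac12|\mathbf n|^2-(a,\mathbf n)+\sum d_u\varphi_u,&\mathsf D_HU&=(H,Y-\mathbf n).
\end{align*}
The potentials cancel in the sum. Using also $\sum_k\alpha_u(H_k)^2=2/d_u$, we obtain
\[
\mathsf WU=-\tfrac12|Y-\mathbf n|^2,\qquad\sum_k(\mathsf D_{H_k}U)^2=|Y-\mathbf n|^2,\qquad\sum_k\mathsf D_{H_k}^2U=2\sum_uy_u .
\]
In logarithmic coordinates $\operatorname{div}\mathsf R=-\sum y_u$, and the other fields are divergence free. So the formal adjoint satisfies
\[
e^{\beta U/2}\mathcal L^*e^{-\beta U/2}=\sum y_u-\frac\beta4|Y-\mathbf n|^2+\frac1\beta\Big(\frac{\beta^2}4|Y-\mathbf n|^2-\beta\sum y_u\Big)=0 .
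\]
Moreover $\mathcal LU=-\frac12|Y-\mathbf n|^2+\frac2\beta\sum y_u$ is bounded above. Since $U$ has compact sublevel sets, the solution never leaves the state space. For a non-explosive equation with locally Lipschitz coefficients, a probability measure that annihilates $\mathcal LC_c^\infty$ is invariant, by Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}.
\end{proof}

We write $Z^{[k]}$ for the component of $Z\in\mathfrak n_-$ along the roots of height $-k$.

\begin{proof}[Proof of Theorem \ref{thmlin}]
We solve $\Gamma_+e^{M_+}=\Gamma_-e^{M_-}$ one height at a time. At height $k$ the equation prescribes $(\ln\Gamma_+-\ln\Gamma_-)^{[k]}$ as a polynomial in the $m_j$ and the components of lower height. This is a rational function that vanishes at $0$ and has poles only in $\R\setminus\{0\}$. Separate its poles according to their sign, normalizing both parts to vanish at $0$. The separation is a Cauchy integral along the imaginary axis, so it is smooth in the data. Uniqueness follows from Liouville's theorem. At height one we find $(\ln\Gamma)^{[1]}=\sum m_jf_j$.

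We claim that
\begin{gather}
\mathsf S\Gamma=-z\partial_z\Gamma,\qquad\mathsf D_H\Gamma=\Gamma H-H\Gamma,\qquad y_u\partial_{y_u}\Gamma=\frac{y_uz}{z-\lambda_u}F_u(\lambda_u)\,\Gamma,\label{var1}\\
\mathsf R\Gamma=e\,\Gamma-\Gamma\,(e+\Theta).\label{var2}
\end{gather}
The first two formulas follow from uniqueness. For any vector field $\mathsf V$,
\[
(\mathsf V\Gamma)\Gamma^{-1}=(\mathsf V\Gamma_\pm)\Gamma_\pm^{-1}+\Ad_{\Gamma_\pm}(\mathsf VM_\pm),
\]
and the first term is regular for $\pm\Re z\geq0$. For $\mathsf V=y_u\partial_{y_u}$ the only pole is therefore that of $\frac{y_uz}{z-\lambda_u}F_u(z)$. Liouville's theorem gives the third formula.

For \eqref{var2}, consider $(\mathsf R\Gamma)\Gamma^{-1}-e+\Ad_\Gamma(e+\Theta)$. It vanishes at $0$ and is bounded at $\infty$, so it suffices to show that it has no poles. We have
\[
\mathsf RM_\pm+\Ad_{e^{M_\pm}}(e+\Theta)=e+\sum_{\eps_\ell=\mp1}m_\ell\av_\ell+\sum_{\eps_j=\pm1}\big(\mathsf Rm_j-m_j^2+m_j\alpha_j(\Theta)\big)f_j .
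\]
For $\pm\Re z\geq0$, only the coefficient of $f_j$ can be singular, at a point $\lambda_u$ with $u\in j$. Put $\phi=z/(z-\lambda_u)$. Then $\mathsf R\phi=-y_u\phi(\phi-1)$, so up to regular terms this coefficient equals
\[
\phi\cdot\Big(\mathsf Ry_u+y_u^2+y_u\sum_{u'\neq u}\frac{\kappa_{uu'}}{d_u}\frac{y_{u'}z}{z-\lambda_{u'}}\Big).
\]
The bracket vanishes at $z=\lambda_u$ by the definition of $\mathsf R$. This proves \eqref{var2}.

Finally, $\mathsf R\Pi_j=m_j\Pi_j$ and $(e+\Theta)\vv_j=m_j\vv_j$. Hence
\[
\mathsf R\psi_j=e\psi_j,\qquad\mathsf S\psi_j=-z\partial_z\psi_j,\qquad\mathsf P\psi_j=A\psi_j,\qquad\mathsf D_H\psi_j=(\omega_j(H)-H)\psi_j ,
\]
and \eqref{lin} is the chain rule.
\end{proof}

We now regard $\Gamma$ and $F_j$ as functions of the measures $\sigma_j=\sum_{u\in j}y_u\delta_{x_u}$, and write $|\sigma|$ for their total mass. By the second formula in \eqref{var1}, $(\ln\Gamma)^{[k]}$ and $F_j^{[k]}$ are homogeneous in $\sigma$, of degrees $k$ and $k-1$.

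\begin{lemma}\label{lembound}
With $C$ depending only on $\mathfrak g$,
\[
|F_j^{[k]}(z)|\leq C|\sigma|^{k-1}\quad(\eps_j\Re z\geq0),\qquad|(\ln\Gamma)^{[k]}(z)|\leq C\Big(\frac{|\sigma||z|}{|\Im z|}\Big)^k\quad(z\notin\R).
\]
If the $\sigma_j$ converge weakly to finite measures on $(0,\infty)$, then $\Gamma$ converges locally uniformly on $\C\setminus\R$, and $F_j$ converges locally uniformly on $\eps_j\Re z>0$. The limits depend only on the limiting measures.
\end{lemma}

\begin{proof}
Let $\rho\in\mathfrak h$ satisfy $\alpha_j(\rho)=1$ for all $j$. By \eqref{var1},
\begin{equation}\label{inteq}
\Ad_{\Gamma(z)}\rho-\rho=\sum_j\int\frac z{z-\eps_jx}\,F_j(\eps_jx)\,\d\sigma_j(x),
\end{equation}
and the kernel is bounded by $|z|/|\Im z|$. The height $k$ part of the left side is $k(\ln\Gamma)^{[k]}$ plus a polynomial in components of lower height.

Suppose the claims for $\ln\Gamma$ hold below height $k$. Since $F_j^{[k]}$ is a polynomial in those components, it obeys the stated bound on the imaginary axis. By the maximum principle it obeys the bound in its half-plane. It converges off the real axis, hence in the open half-plane by Vitali's theorem. Now \eqref{inteq} gives the claims for $(\ln\Gamma)^{[k]}$. Interlacing two approximating sequences shows that the limits do not depend on the sequence.
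\end{proof}

\section{Part II. Asymptotics: proof of Theorem \ref{main}}\label{part2}
In Sections \ref{secmacro}--\ref{secconv}, $e_0$ may be any nonzero real root vector of weight $-\theta$. Its normalization is fixed in Section \ref{secconst}.

\subsection{The macroscopic limit}\label{secmacro}
For measures $\mu_j$ on $(0,\infty)$ of masses $\nu_j$, let
\[
I(\mu)=\frac12\sum_{j,\ell}\kappa_{j\ell}\iint\ln\frac1{|\eps_jx-\eps_\ell x'|}\,\d\mu_j(x)\,\d\mu_\ell(x')+\sum_jd_j\int V_j\,\d\mu_j .
\]
We interpret $I$ through the rearrangement \eqref{energy} with $a=0$, and set $I=\infty$ if some $\int V_j^+\d\mu_j$ diverges. Put $\hat\mu_j=n^{-1}\sum_{u\in j}\delta_{x_u}$.

\begin{lemma}\label{lemLLN}
$I$ has a unique minimizer $\mu$, and $\hat\mu_j\to\mu_j$ weakly on $(0,\infty)$ in probability. All moments of $\int V_j^+\d\hat\mu_j$ are bounded in $n$.
\end{lemma}

\begin{proof}
By \eqref{coer}, on a set $\{\mathcal E\leq Ln^2\}$ the measures $\hat\mu_j$ are tight and $\ln^+x$ is uniformly integrable. Along any sequence of such configurations with $\hat\mu\to\mu'$, the second term of \eqref{energy}, divided by $n^2$, therefore converges. The other terms have integrands that are bounded below, so Fatou's lemma and truncation apply to them. Hence
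\[
\liminf n^{-2}\mathcal E\geq I(\mu').
\]
The same argument shows that $I$ is lower semicontinuous with compact sublevel sets.

If $I(\mu')<\infty$, each $\mu'_j$ has finite logarithmic energy. The matrix $\kappa$ is positive definite, and so is the logarithmic kernel on signed measures of mass zero. Thus $I$ is strictly convex where it is finite, and it has a unique minimizer $\mu$.

Restrict $\mu$ to a large compact set, restore the masses, and average over dilations close to the identity. By dominated convergence and convexity, this gives bounded, compactly supported densities with energy arbitrarily close to $I(\mu)$. Jensen's inequality for the corresponding product measures gives
\[
\mathcal Z_n\geq\exp\big(-\tfrac\beta2n^2(I(\mu)+o(1))\big).
\]
Outside a given neighbourhood of $\mu$ we have $\mathcal E\geq n^2(I(\mu)+\varepsilon)$ for some $\varepsilon>0$ and all large $n$, by the first paragraph. By \eqref{coer}, for every $\eta>0$,
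\[
\int e^{-\eta\beta\mathcal E/2}\prod\d\ln x_u\leq e^{C\eta n^2+C_\eta n}.
\]
Write $\mathcal E=(1-\eta)\mathcal E+\eta\mathcal E$ with $\eta$ small. The complement of the neighbourhood then has probability at most $e^{-c_2n^2}$ for some $c_2>0$. The same splitting with $\eta=\frac12$ gives $\mathbb P_n(\int V_j^+\d\hat\mu_j>L)\leq e^{-c_3n^2L}$ for large $L$ and some $c_3>0$.
\end{proof}

Let $\hat\sigma_j=\sigma_j/n$, and let $\hat\Gamma,\hat F_j,\hat\Theta$ be the functions attached to these measures. The weights are independent with mean one, so $\hat\sigma_j\to\mu_j$ in probability. By Lemma \ref{lemLLN} and Minkowski's inequality,
\[
J_n:=\Big(1+\sum_j\int(1+|V_j'|)\,\d\hat\sigma_j\Big)^h
\]
is bounded in every $L^q$ with $q<\infty$. Since $V_j'=o(V_j)$, the expectation of $\int_{x>K}|V_j'|\,\d\hat\sigma_j$ tends to $0$ as $K\to\infty$, uniformly in $n$.

Let $\Gamma^\mu,F_j^\mu,m_j^\mu,\Theta^\mu$ be the limits attached to $\mu$ by Lemma \ref{lembound}. That lemma and the preceding estimates give
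\begin{equation}\label{A1}
-\sum_j\eps_j\int V_j'(x)\hat F_j(\eps_jx)\,\d\hat\sigma_j\longrightarrow A_1:=-\sum_j\eps_j\int V_j'(x)F^\mu_j(\eps_jx)\,\d\mu_j
\end{equation}
in $L^1$. We define the real number $c$ by
\begin{equation}\label{defc}
A_1^{[h-1]}=c\,e_0 .
\end{equation}

\subsection{The spectral determinants}
Fix $j$. Let $W_k$ be the span of the vectors obtained from $\vv_j$ by applying at most $k$ elements of $\mathfrak n_-$. By the Poincar\'e--Birkhoff--Witt theorem, $W_k$ is stable under $\mathfrak h\oplus\mathfrak n_+$. Its weights have the form $\omega_j-\gamma$, with $\gamma$ a sum of at most $k$ positive roots. By \eqref{adm},
\begin{equation}\label{rate}
k+\gamma(a)\geq\delta k\qquad\text{for every weight $\omega_j-\gamma$ of $W_k$}.
\end{equation}

\begin{lemma}\label{lemseries}
Almost surely $g_\tau(\zeta)\vv_j$ converges locally uniformly as $\tau\to\infty$, to an entire function of order at most $1/h$.
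\end{lemma}

\begin{proof}
Put $\alpha_0=-\theta$. The Dyson series of $g_\tau\vv_j$ is a sum over words $e_{i_q}\cdots e_{i_1}\vv_j$ with $0\leq i_l\leq p$, integrated over $\tau>\tau_1>\dots>\tau_q>\tau_{q+1}=0$. Consider a word that gives a nonzero vector. Suppose its first $l$ letters include $k_l$ copies of $e_0$ and produce the weight $\omega_j-\gamma_l$. This is a weight of $W_{k_l}$, and $\gamma_l$ has height $hk_l-l$. Hence $0\leq hk_l-l\leq C_0$ for a constant $C_0$.

Put $\Delta_l=\tau_l-\tau_{l+1}$. After summation by parts, the integrand is
\begin{equation}\label{dyson}
\zeta^{k_q}\exp\Big(-\sum_l\big(k_l+\gamma_l(a)\big)\Delta_l+\sqrt{2/\beta}\sum_l\alpha_{i_l}(B_{\tau_l})\Big).
\end{equation}
The first sum is at least $\frac\delta h\sum l\Delta_l$, by \eqref{rate}. Brownian motion grows sublinearly and $\sum\tau_l=\sum l\Delta_l$. So the second term is at most $Cq+\frac\delta{2h}\sum l\Delta_l$, with $C$ random and finite.

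Integrating over all $\Delta_l>0$, the words of length $q$ contribute at most $C^q(1+|\zeta|)^{(q+C_0)/h}/q!$. The lemma follows by dominated convergence.
\end{proof}

\subsection{Convergence at the hard edge}\label{secconv}
By Theorem \ref{thmdiff} we can run \eqref{SDE} in its stationary state for all $t\in\R$. Let $\psi_t^{(k)}$ and $A_t^{(k)}$ be the coefficients of $\zeta^k$ in $\psi_j(\zeta/n^h)$ and $A(\zeta/n^h)$ at time $t$. Then $\psi^{(0)}=\vv_j$ and $A^{(0)}=0$. Since $\ln\Gamma(z)=O(z)$, we have $\psi^{(k)}\in W_k$. Equation \eqref{lin} becomes
\begin{equation}\label{tri}
\d\psi^{(k)}=\big((e-k)\psi^{(k)}+R^{(k)}\big)\d t+\big(\circ\d X-\omega_j(\circ\d X)\big)\psi^{(k)},\qquad R^{(k)}=\sum_{l=1}^kA^{(l)}\psi^{(k-l)},
\end{equation}
where
\[
A^{(l)}=-n^{1-h}\sum_u\eps_u^l\,V_u'(x_u)\,y_u\,(n^hx_u)^{1-l}F_u(\lambda_u).
\]

\emph{The coefficients.} By homogeneity, the height $k$ part of $A^{(1)}$ is $n^{k+1-h}$ times the height $k$ part of the left side of \eqref{A1}. Only the lowest root survives in the limit:
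\begin{equation}\label{Aconv}
\E\,|A_t^{(1)}-c\,e_0|\longrightarrow0 .
\end{equation}
For $l\geq2$, use $|F_u(\lambda_u)|\leq Cn^{h-2}(1+|\hat\sigma|)^{h-2}$ and treat $x_u\leq1$ and $x_u>1$ separately. This gives
\begin{equation}\label{Ahigh}
|A^{(l)}|\leq\frac Cn\,J_n\,(1+\Xi)^{l-1},\qquad\Xi=\sum_u\frac{1+y_u}{n^hx_u}.
\end{equation}
Up to sign, the coefficients of $\vv_j$ and $f_j\vv_j$ in $\psi^{(1)}$ are $\sum_{u\in j}(n^hx_u)^{-1}$ and $\sum_{u\in j}y_u(n^hx_u)^{-1}$. So $\Xi$ is bounded by a constant times the sum of $|\psi^{(1)}|$ over the $p$ levels.

\emph{The propagator.} For $k\geq1$, let $T_k(t,s)$ be the solution operator of \eqref{tri} on $W_k$ with $R^{(k)}=0$. It does not depend on $n$. The gauge factor $e^{\omega_j(X_t)-X_t}$ turns \eqref{tri} into an ordinary differential equation, so what follows is pathwise.

Since $e$ is nilpotent, $T_k(t,s)$ is a finite sum of iterated integrals over partitions of $[s,t]$. A subinterval $[s',s'']$ spent in the weight $\omega_j-\gamma$ contributes the factor $\exp(-k(s''-s')-\gamma(X_{s''}-X_{s'}))$. By \eqref{rate}, for each $\eta>0$,
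\begin{equation}\label{prop}
\|T_k(t,s)\|\leq C_\eta\,e^{-\delta(t-s)/2+\eta|s|},\qquad s\leq t\leq0,
\end{equation}
where $C_\eta$ is almost surely finite and depends only on $B$.

For a process $Z$ put
\[
\|Z\|_\eta=\sup_{t\leq0}e^{\eta t}|Z_t|,\qquad[Z]_\eta=\int_{-\infty}^0e^{\eta t}|Z_t|\,\d t,\qquad(\mathcal I_kZ)_t=\int_{-\infty}^tT_k(t,s)Z_s\,\d s .
\]
Then $[ZZ']_{2\eta}\leq[Z]_\eta\|Z'\|_\eta$, and \eqref{prop} gives
\begin{equation}\label{cont}
\|\mathcal I_kZ\|_{2\eta}\leq C_\eta[Z]_\eta,\qquad0<\eta<\delta/4 .
\end{equation}
For fixed $n$ the law of $\psi_s^{(k)}$ does not depend on $s$. So $T_k(t,s)\psi^{(k)}_s\to0$ in probability as $s\to-\infty$. Variation of constants then yields
\begin{equation}\label{duh}
\psi^{(k)}=\mathcal I_kR^{(k)},
\end{equation}
provided that $[R^{(k)}]_\eta<\infty$ for some $\eta<\delta/4$.

\emph{The limit.} Define $\phi^{(0)}=\vv_j$ and $\phi^{(k)}=\mathcal I_k(c\,e_0\phi^{(k-1)})$. By \eqref{cont}, all the norms $\|\phi^{(k)}\|_\eta$ are finite, and their laws do not depend on $n$. We claim that
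\begin{equation}\label{claim}
\|\psi^{(k)}-\phi^{(k)}\|_\eta\longrightarrow0\quad\text{in probability, for all $k$ and all }\eta>0 .
\end{equation}
It is enough to consider small $\eta$. By stationarity and \eqref{Aconv}, $\E[A^{(1)}-ce_0]_\eta\to0$. With \eqref{cont} and \eqref{duh}, this proves the case $k=1$ for every level.

It follows that $\|\Xi\|_\eta$ is tight for every $\eta>0$. Since $\E[J_n]_\eta$ is bounded, \eqref{Ahigh} shows that $[A^{(l)}]_\eta$ is finite and tends to $0$ in probability for $l\geq2$. If \eqref{claim} holds below $k$, we conclude that
\[
[R^{(k)}-ce_0\phi^{(k-1)}]_\eta\to0 .
\]
Now \eqref{cont} and \eqref{duh} give \eqref{claim} for $k$.

To identify the limit, put $\chi_t(\zeta)=e^{\omega_j(X_t)-X_t}\sum_k(e^t\zeta)^k\phi_t^{(k)}$. Coefficient by coefficient,
\begin{equation}\label{chi}
\frac{\d\chi_t}{\d t}=\Big(\sum_{i=1}^pe^{-\alpha_i(X_t)}e_i+c\zeta\,e^{t+\theta(X_t)}e_0\Big)\chi_t .
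\end{equation}
The process $\tau\mapsto-X_{-\tau}$ has the same law as $X$, and we use it in \eqref{oper}. The solution of \eqref{chi} that equals $\vv_j$ at time $-\tau$ then equals $g_\tau(c\zeta)\vv_j$ at time $0$. Its coefficients are the iterated integrals that define $\phi_0^{(k)}$, cut off at $-\tau$. Hence
\[
\sum_k\zeta^k\phi_0^{(k)}=\lim_{\tau\to\infty}g_\tau(c\zeta)\vv_j .
\]
The $\vv_j$-component of $\psi_j$ is $\Pi_j$. So in this coupling every Taylor coefficient of $\Pi_j(\zeta/n^h)-Q_j(c\zeta)$ tends to $0$ in probability, for all levels at once. Since $|\Pi_j(\zeta/n^h)|\leq e^{|\zeta|\Xi}$ and $\Xi$ is tight, the convergence is locally uniform. This proves part (2) of Theorem \ref{main}, with $c$ given by \eqref{defc}.

\begin{lemma}\label{leminf}
Almost surely no Taylor coefficient of $Q_j$ at the origin vanishes.
\end{lemma}

\begin{proof}
Take $c=1$. The processes $\phi_t^{(k)}$ are defined for all $t$, and they are stationary and adapted. Let $\vv_j^*$ be the functional that extracts the coefficient of $\vv_j$, and let $\chi^{(k)}$ be the coefficients of $\chi$. Fix $k$, and put
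\[
\mathcal T=\{t\in[0,1]:\vv_j^*(\chi_t^{(k)})=0\}.
\]
By stationarity, it suffices to prove that $\mathcal T$ is almost surely a Lebesgue null set.

Suppose that $\ell(\chi^{(l)})=0$ a.e.\ on $\mathcal T$, for a real linear functional $\ell$ and some $l\leq k$. This function is $C^1$, so its derivative $Z=Z_0+\dots+Z_p$ also vanishes a.e.\ on $\mathcal T$. By \eqref{chi},
\[
Z_0=e^{t+\theta(X_t)}\ell(e_0\chi^{(l-1)}),\qquad Z_i=e^{-\alpha_i(X_t)}\ell(e_i\chi^{(l)})\quad(i\geq1).
\]
The process $Z$ is a continuous semimartingale. By the occupation times formula, its quadratic variation does not charge its zero set. Hence $\sum_{i=0}^pZ_i\alpha_i=0$ a.e.\ on $\mathcal T$. Up to scale there is only one linear relation among $\alpha_0,\dots,\alpha_p$, and its coefficients are positive. Since $\sum Z_i=0$, every $Z_i$ vanishes a.e.\ on $\mathcal T$.

Now $e_0\vv_j\neq0$. By irreducibility, there is a real element $\mathsf u$ of the enveloping algebra of $\mathfrak n_+$ with $\mathsf ue_0\vv_j=\vv_j$. Iterating the previous step shows that $\vv_j^*((\mathsf ue_0)^k\chi^{(0)})$ vanishes a.e.\ on $\mathcal T$. This quantity equals $1$, so $\mathcal T$ is null.
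\end{proof}

\subsection{The constant $c$}\label{secconst}
We use two classical facts; see \cite{Ko}. First, $e+e_0$ is regular semisimple. Second, the invariant polynomials on $\mathfrak g$ are generated in degrees at most $h$, and the generators restrict to a proper map on $\mathfrak h$ with finite fibres.

Conjugating by $s^\rho$ shows that $s^{-1}(e+s^he_0)$ is conjugate to $e+e_0$. So the generators of degree less than $h$ vanish on $e+e_0$, and an invariant of degree $h$ does not.

\emph{The spectral curve.} Fix $z\notin\R$. By \eqref{var1}, \eqref{var2}, homogeneity and Lemma \ref{lembound},
\[
n^{-1}\mathcal L\hat\Gamma=(e+\hat A)\hat\Gamma-\hat\Gamma(e+\hat\Theta)+O(n^{-1}J_n^C),
\]
where
\[
\hat A(z)=\sum_j\int xV_j'(x)\frac{z}{z-\eps_jx}\,\hat F_j(\eps_jx)\,\d\hat\sigma_j .
\]
Both $\hat\Gamma(z)$ and $\mathsf D_H\hat\Gamma(z)$ are square integrable, so stationarity gives $\E\,\mathcal L\hat\Gamma(z)=0$. Let $A^\mu$ be the limit of $\hat A$. Letting $n\to\infty$, we obtain
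\begin{equation}\label{lax}
(e+A^\mu(z))\,\Gamma^\mu(z)=\Gamma^\mu(z)\,(e+\Theta^\mu(z)).
\end{equation}

Let $z\to0$ in a sector $\varepsilon\leq\arg z\leq\pi-\varepsilon$. Then $A^\mu(z)/z\to A_1$ by dominated convergence. So, after conjugation by $z^{\rho/h}$, the element $z^{-1/h}(e+A^\mu(z))$ tends to $e+ce_0$. By \eqref{lax}, every invariant polynomial $P$ satisfies
\begin{equation}\label{inv}
P\big(z^{-1/h}\Theta^\mu(z)\big)\longrightarrow P(e+ce_0).
\end{equation}
By properness, the set of limit points of $z^{-1/h}\Theta^\mu(z)$ is nonempty and connected. It lies in a finite fibre, so it is a single point. Thus there are constants $b_j$ with
\[
s^{-1/h}m_j^\mu(sz)\to b_j(-\eps_jz)^{1/h}\qquad(s\downarrow0,\ \Im z>0).
\]
For $\eps_j\Re z\leq0$ we have $|m^\mu_j(z)|\leq C|m^\mu_j(\mathrm i|z|)|$. By Vitali's theorem the convergence extends to $z=-\eps_j$, where it reads
\[
s^{-1/h}\int\frac s{s+x}\,\d\mu_j(x)\longrightarrow b_j .
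\]
Hence $b_j\geq0$. Karamata's theorem for Stieltjes transforms \cite[\S1.7]{BGT} turns this into
\[
x^{-1/h}\mu_j((0,x])\longrightarrow\frac{\sin(\pi/h)}{\pi/h}\,b_j .
\]

We claim that $b=b_*w$ for some $b_*\geq0$. In rank one there is nothing to prove. Otherwise $h>2$, and the quadratic invariant vanishes on $e+ce_0$. Put $b_\pm=\sum_{\eps_j=\pm1}b_j\av_j$. By \eqref{inv}, the vector $e^{-\mathrm i\pi/2h}b_++e^{\mathrm i\pi/2h}b_-$ is isotropic. The real part of this equation is
\[
\sum_{j\neq\ell}|\kappa_{j\ell}|\,b_jb_\ell=2\cos(\pi/h)\sum_jd_jb_j^2 .
\]
This is the case of equality in the Rayleigh characterization of the top eigenvalue in \eqref{PF}, which proves the claim. Hence \eqref{inv} becomes
\begin{equation}\label{bc}
P\big(b_*\Theta_w(z)\big)=P(e+cze_0)\qquad\text{for all invariant }P .
\end{equation}
In particular $c\neq0$ if and only if $b_*>0$.

\emph{An example with $b_*>0$.} Choose compactly supported measures $\tilde\mu_j$ of masses $\nu_j$, whose densities are smooth on $(0,\infty)$ and equal $w_jx^{1/h-1}$ near $0$. Set
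\[
\tilde V_j(x)=\sum_\ell\frac{\kappa_{j\ell}}{d_j}\int\ln|\eps_jx-\eps_\ell x'|\,\d\tilde\mu_\ell(x')+r(x),
\]
where $r\geq0$ is smooth, vanishes on the supports, and equals $x$ for large $x$.

If the densities were pure powers on the whole half-line, their contribution to $x\tilde V_j'(x)$ would be
\[
\frac{\pi x^{1/h}}{\sin(\pi/h)}\Big(2\cos(\pi/h)\,w_j-\sum_{\ell\neq j}\frac{|\kappa_{j\ell}|}{d_j}w_\ell\Big)=0 .
\]
The true measures differ from the pure powers only away from the origin. So $x\tilde V_j'(x)$ is analytic at $0$ and vanishes there. Therefore $\tilde V_j$ satisfies \eqref{pot} and has bounded derivative. By construction $\tilde\mu$ satisfies the Euler--Lagrange conditions for $I$, and by convexity it is the minimizer. Thus $b_*>0$ in this example.

For this example, \eqref{bc} says that $\Theta_w(z)$ and $e+cb_*^{-h}ze_0$ have the same invariants. Both are semisimple, so they are conjugate. After rescaling $e_0$ we may therefore assume \eqref{norm}. With this normalization, \eqref{bc} in degree $h$ gives $c=b_*^h$ for all potentials. This proves \eqref{density}.

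\emph{Increasing potentials.} Suppose that $\inf V_j'>0$ for all $j$. For small $s>0$, each function $V_j(x)-\tilde V_j(sx)$ is increasing. So the model with potentials $V_j$ is the model with potentials $\tilde V_j(s\,\cdot)$, reweighted by a decreasing function of the particles.

The pair factors in \eqref{gas} are $(x'-x)^q\mathbf 1_{x<x'}$ and $(x+x')^{-q}$ with $q>0$. They are totally positive of order two. For a product of such factors and one-body weights, any two decreasing functions are nonnegatively correlated; this is the FKG inequality \cite{KR}. Apply it to the reweighting and to $\hat\mu_j((0,x])$, and let $n\to\infty$. We obtain $\mu_j((0,x])\geq\tilde\mu_j((0,sx])$, and so $c>0$. This completes part (1).

\begin{proof}[Proof of Theorem \ref{main}, part (3)]
Apply part (2) to any potentials with $c>0$. By Hurwitz's theorem, all zeros of $Q_j$ lie in $\eps_j(0,\infty)$. By Lemma \ref{lemseries}, $Q_j$ has order less than one, and $Q_j(0)=1$. So $Q_j$ equals its canonical product, which is infinite by Lemma \ref{leminf}. The statements about $x_{j,r}$ follow from part (2) and Hurwitz's theorem.
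\end{proof}

\subsection{The chain and the one-matrix case}\label{secchain}
For $\mathfrak g=\mathfrak{sl}_{p+1}$ we have
\[
h=p+1,\qquad w_j=\frac{\sin(\pi j/h)}{\sin(\pi/h)},\qquad e_0=-E_{p+1,1},
\]
and $Q_j$ is the limit of the leading principal $j\times j$ minor of $g_\tau$. Put $\partial_\ell=e^{-\alpha_\ell(X_\tau)}\frac{\d}{\d\tau}$. Each row of $g_\tau$ has the form $(f^{[0]},\dots,f^{[p]})$, where $f^{[p]}=f$, $f^{[\ell-1]}=\partial_\ell f^{[\ell]}$, and
\begin{equation}\label{scalar}
-e^{\tau+\theta(X_\tau)}\frac{\d}{\d\tau}\,\partial_1\partial_2\cdots\partial_p\,f=\zeta f .
\end{equation}
The $j\times j$ minor vanishes exactly when \eqref{scalar} has a nonzero solution with
\[
f^{[j]}(0)=\dots=f^{[p]}(0)=0,\qquad f^{[0]}(\tau)=\dots=f^{[j-1]}(\tau)=0 .
\]
Level $j$ is therefore the limit as $\tau\to\infty$ of the spectrum of this boundary value problem, multiplied by $(-1)^{j-1}$. All levels come from the same operator.

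For $p=1$, \eqref{scalar} is \eqref{SBO}, with a Dirichlet condition at $0$ and a Neumann condition at $\infty$. In this case $c=\int V'\d\mu$, and Theorem \ref{main} contains the eigenvalue limits of \cite{RR,RW}. For $p=2$ the operator is a random version of the cubic string \cite{LS}, the problem in which Cauchy biorthogonal polynomials first arose.

\subsection{Comparison with \cite{BGS3,BB}}\label{secBB}
Take the chain \eqref{chain} with $V_j(x)=x$, so that $c>0$. For $p=2,3$, the correlation kernels converge on the scale $c_0n^{-p-1}$ to those of the Meijer-G field, uniformly on compact subsets of $(0,\infty)$ \cite[Theorem 2.12]{BB}. Theorem \ref{main} describes the same limit. Hence, for $p=2,3$ and $\beta=2$, the Meijer-G field is the joint law of the $p$ spectra of \eqref{scalar}, up to a deterministic dilation.

For $p=3$ the dilation is trivial. The spectral curve in \cite{BB} gives $m_1^\mu(z)^4\sim-\frac{16}{27}z$ as $z\to0$. So $c=16/27$, which is the reciprocal of the constant $c_0=27/16$ found there.

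The special functions of \cite{BB} also appear for every $p$. Put $a_{1s}=a_1+\dots+a_s$. Only the words $(e_1\cdots e_pe_0)^k$ contribute to $Q_1$. We take expectations in \eqref{dyson} one time interval at a time. If $1+a_{1s}>2/\beta$ for all $s$, this gives
\[
\E\,Q_1(\zeta)=\sum_{k=0}^\infty\frac{(-\zeta)^k}{k!\,\prod_{s=1}^p(1+a_{1s}-2/\beta)_k}.
\]
At $\beta=2$ we may raise $a_1$ by one, which accounts for the normalization $\Pi_1(0)=1$. The series is then a multiple of the entire Meijer G-function in the first column of the origin parametrix of \cite{BB}.

\end{document}
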